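\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label={\upshape(\alph*)},ref=\alph*}

\newcommand{\Z}{\mathbb{Z}} \newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}} \newcommand{\T}{\mathbb{T}} \newcommand{\cQ}{\mathcal{Q}}
\newcommand{\s}{\mathrm{s}} \newcommand{\uu}{\mathrm{u}}
\DeclareMathOperator{\wind}{wind} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn} \DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}

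\begin{document}

\title{Correcting almost representations of torus bundle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which groups $\Z^d\rtimes_A\Z$ are stable in the operator norm, and we show that, for hyperbolic $A$, winding numbers are the only obstruction to stability exactly when $d=2$. The positive results come from a lifting theorem for homeomorphisms of two-dimensional spaces, whose proof uses Bochi's capturing towers.
\end{abstract}

\maketitle

\section{Introduction}

Stability problems ask whether matrices that nearly satisfy some equations are near matrices that satisfy them exactly, uniformly in the size of the matrices. For group relations and the operator norm, the subject goes back to Kazhdan \cite{Kaz} and Voiculescu \cite{Voi}; see \cite{Dad,ESS,Wil} for its later development. We begin with the definitions.

An \emph{asymptotic representation} of a countable group $\Gamma$ is a sequence of maps $\varphi_n\colon\Gamma\to\mathrm{U}(k_n)$ such that
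\[
\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|\to0\quad\text{for all }g,h\in\Gamma,
\]
where $\|\cdot\|$ is the operator norm. We call it \emph{correctable} if there are homomorphisms $\rho_n\colon\Gamma\to\mathrm{U}(k_n)$ with $\|\varphi_n(g)-\rho_n(g)\|\to0$ for all $g$. The group is \emph{stable} (or \emph{matricially stable}) if all its asymptotic representations are correctable.

The basic obstruction is the \emph{winding number}
\begin{equation}\label{e.wind}
\wind(x,y)\coloneqq\frac1{2\pi i}\tr\log(xyx^{-1}y^{-1})\in\Z,
\end{equation}
defined for unitary matrices with $\|xy-yx\|<1$. It is locally constant and vanishes on commuting pairs, but it equals $\pm1$ on the clock and shift matrices. Thus $\Z^2$ is not stable \cite{Voi,EL}. Gong and Lin \cite{GL} and Eilers, Loring, and Pedersen \cite{ELP2} proved that $\Z^2$ has no other obstruction. The Klein bottle group is stable \cite{ELP1}, and Eilers, Shulman, and S{\o}rensen \cite{ESS} decided stability for all crystallographic groups. Dadarlat \cite{Dad} showed that, in a large class of groups, stability forces the rational cohomology to vanish in all positive even degrees.

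Willett \cite[Section~1]{Wil} asks whether the vanishing of the known obstructions is enough for correctability. For fundamental groups of closed aspherical $3$-manifolds, he proves that an asymptotic representation with zero winding numbers becomes correctable after one adds true representations to it \cite[Theorem~1.16]{Wil}. There is no control on the size of the added summands, and for $\Z^3$ they cannot be omitted. He leaves higher dimensions open, apart from rational results. Other recent positive results \cite{FFW,LS} also enlarge the matrices.

Here we settle the stability problem, with no enlargement, for torus bundles over the circle. Their fundamental groups are
\[
\Gamma_A\coloneqq\Z^d\rtimes_A\Z,\qquad A\in\mathrm{GL}(d,\Z),\quad d\ge1.
\]

\begin{theorem}\label{t.main}
The group $\Gamma_A$ is stable if and only if either $d=1$ and $A=-1$, or $d=2$, $\det A=-1$, and $\tr A\ne0$.
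\end{theorem}

For example, three unitary matrices that nearly satisfy
\[
ab=ba,\qquad tat^{-1}=ab,\qquad tbt^{-1}=a
\]
are near three unitary matrices of the same size that satisfy these relations exactly. We know of no earlier example of a closed aspherical $3$-manifold with stable fundamental group.

The matrix $A$ is \emph{hyperbolic} if it has no eigenvalue of modulus $1$. In that case $H_2(\Gamma_A)$ is generated by the image of $H_2(\Z^d)$. So the relevant winding numbers of an asymptotic representation are $\wind(\varphi_n(e_i),\varphi_n(e_j))$, where $e_1,\dots,e_d$ is the standard basis of $\Z^d$. We say that they \emph{vanish} if they are zero for all large $n$.

\begin{theorem}\label{t.conditional}
Let $A\in\mathrm{GL}(d,\Z)$ be hyperbolic.
\begin{enumerate}
\item If $d=2$, then an asymptotic representation of $\Gamma_A$ is correctable if and only if its winding numbers vanish.
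\item If $d\ge3$, then $\Gamma_A$ has a non-correctable asymptotic representation whose winding numbers vanish.
\end{enumerate}
\end{theorem}

Part (a) removes the added summands from Willett's theorem for all torus bundles with Sol geometry.

\begin{remark}
Rational cohomology does not account for the negative results. Suppose that $\det A=-1$ and that the characteristic polynomial of $A$ has Galois group $S_d$. Then no nonempty product of distinct eigenvalues equals $1$, so $\Gamma_A$ has the rational cohomology of a circle. When $d=3$, our obstruction even survives the addition of true representations. Hence Willett's theorem does not extend to closed aspherical $4$-manifolds, not even to those with the rational cohomology of a circle.
\end{remark}

To explain the proofs, recall that a representation of $\Gamma_A$ consists of a representation of $C(\T^d)$ and a unitary $u$ that implements a toral automorphism. Suppose that this holds only approximately, but that $u$ permutes the lines of a joint eigenbasis for $C(\T^d)$. Then the joint eigenvalues form periodic pseudo-orbits, and the closing lemma corrects them. The problem is to bring $u$ to this form.

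Along a tall tower, a large change of $u$ can be divided into many small ones. Periodic points force some towers to be short, and the operator norm does not allow us to discard these. Bochi \cite{Boc} met the same difficulty when perturbing linear cocycles. He resolved it with towers that \emph{capture} each entering orbit for a long time. We use the capturing time to rotate the subspace that enters a short tower into the subspace that leaves it. The short tower then splits into a tall tower of subspaces and an invariant remainder.

Bochi's towers need a zero-dimensional space, so we must also replace continuous functions by commuting projections. This can be done in dimension two, where generic cuts have no triple points. The outcome is Theorem~\ref{t.lift}, which applies to a general class of homeomorphisms.

Section~\ref{s.towers} contains the tower argument, and Section~\ref{s.signs} constructs the commuting projections. They are combined in Section~\ref{s.lift}. Sections~\ref{s.parity} and~\ref{s.thin} give two different obstructions, for $d=3$ and for $d\ge4$. We prove the theorems above in Section~\ref{s.bundles}, and Section~\ref{s.comments} discusses related work and remaining questions.

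\medskip
\noindent\textbf{Notations:} We write $\cQ$ for any algebra of the form $\prod_nM_{k_n}(\C)/\bigoplus_nM_{k_n}(\C)$, that is, bounded sequences modulo null sequences, and $[x_n]$ for the class of a sequence. A \emph{symmetry} is a self-adjoint unitary. A \emph{partition of unity} in $\cQ$ or in $M_k(\C)$ is a finite family of projections with sum $1$. Unitaries and partitions of unity in $\cQ$ lift to sequences of the same kind. Homomorphisms of $C^*$-algebras are unital and preserve adjoints. A homomorphism $\pi$ into $\cQ$ \emph{lifts} if $\pi=[\pi_n]$ for homomorphisms $\pi_n$. Lifts need only be defined for large $n$.

\section{Towers and monomial matrices}\label{s.towers}

\begin{definition}
Let $S$ be a homeomorphism of a compact metric space. A \emph{tower} of \emph{height} $\ell$ with \emph{base} $B$ is a disjoint union $K=B\sqcup SB\sqcup\dots\sqcup S^{\ell-1}B$. These $\ell$ sets are its \emph{floors}. The tower is \emph{$N$-capturing} if $S^j(K\setminus SK)\subseteq K$ for $0\le j<N$.
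\end{definition}

Thus every maximal run of an orbit inside an $N$-capturing tower has length at least $N$, possibly infinite.

\begin{theorem}[Bochi {\cite[Theorem~4.1]{Boc}}]\label{t.Bochi}
Let $S$ be a homeomorphism of a zero-dimensional compact metric space, having only finitely many points of period less than $N$. Then the space can be partitioned into finitely many $N$-capturing towers with clopen floors of arbitrarily small diameter.
\end{theorem}

A unitary matrix is \emph{monomial} in an orthonormal basis if it permutes the lines spanned by the basis vectors.

\begin{proposition}\label{p.monomial}
For all $m\ge1$ and $\epsilon>0$ there is $R\ge1$ with the following property. Let $p_1,\dots,p_m$ be a partition of unity in $\cQ$, and let $u\in\cQ$ be a unitary such that
\begin{equation}\label{e.commute}
[p_s,u^jp_{s'}u^{-j}]=0\quad\text{for all $s,s'$ and all $|j|\le R$.}
\end{equation}
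Then there are partitions of unity $(p_{s,n})_s$ lifting $(p_s)_s$, unitaries $u'_n$ with $\|[u'_n]-u\|\le\epsilon$, and orthonormal bases in which the $p_{s,n}$ are diagonal and $u'_n$ is monomial.
\end{proposition}

The rotation in Step 1 below is Berg's technique \cite{Berg}. Dividing a unitary along a tower, as in Step 2, is also a classical device; see \cite{Pim,Put}.

\begin{proof}
Let $S$ be the shift on $\{1,\dots,m\}^\Z$, so $(Sx)_i=x_{i+1}$. Fix an integer $L\ge2$ with $5/(L-1)\le\epsilon$, and put $N\coloneqq4L$. For a word $q=q_0\cdots q_{l-1}$, let $[q]$ be the cylinder $\{x: x_0\cdots x_{l-1}=q\}$. By Theorem~\ref{t.Bochi}, partition the shift space into $N$-capturing towers, with clopen floors so small that each floor, and also its image under $S$, lies in a single cylinder of length $L$. Choose $R_0\ge1$ such that the images of the floors under $S^j$, $|j|\le N$, depend only on the coordinates in $(-R_0,R_0]$. Let $R\coloneqq2R_0$.

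By \eqref{e.commute}, the assignment $\{x:x_j=s\}\mapsto u^{-j}p_su^j$ extends to a projection-valued measure $p(\cdot)$ on the finite algebra of sets that depend on the coordinates in $[-R_0,R_0]$. We have $up(E)u^*=p(SE)$ for $E$ in the subalgebra $\mathcal E$ corresponding to $(-R_0,R_0]$. Lift $p(\cdot)$ to projection-valued measures $p_n(\cdot)$, and lift $u$ to unitaries $u_n$. The sum of $p_n(SE)u_np_n(E)$ over the atoms $E$ of $\mathcal E$ is another lift of $u$. We replace $u_n$ by the unitary part of this sum.

Now fix a large $n$, write $u$ for $u_n$, and let $H_E$ be the range of $p_n(E)$. Then
\[
uH_E=H_{SE}\quad\text{for all }E\in\mathcal E.
\]
We will find $u'$ with $\|u'-u\|\le\epsilon$ that is monomial in a basis whose vectors each lie in some $H_{[s]}$.

\smallskip
\emph{Step 1: short towers.}
Let $K$ be a tower of height $\ell<L$, with floors numbered modulo $\ell$. Its entrance $I\coloneqq K\setminus SK$ lies in floor $0$, and its exit $O\coloneqq K\setminus S^{-1}K$ lies in floor $\ell-1$. While an orbit stays in $K$, its floor number increases by one at each step. Let $h$ be the multiple of $\ell$ with $L\le h<L+\ell$, and set
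\[
I_j\coloneqq S^jI,\qquad O_j\coloneqq S^{j-h+1}O\qquad(0\le j<h).
\]
Since $K$ is $N$-capturing and $2h<N$, these $2h$ sets are pairwise disjoint subsets of $K$. Both $I_j$ and $O_j$ lie in floor $j$. Moreover $S(K\setminus O)=K\setminus I$, so $\dim H_I=\dim H_O$.

Choose a unitary $\iota\colon H_{I_0}\to H_{O_0}$. Identify $W_j\coloneqq H_{I_j}\oplus H_{O_j}$ with $H_I\oplus H_I$ by $(\xi,\eta)\mapsto u^j\xi+u^j\iota\eta$. In these coordinates $u\colon W_{j-1}\to W_j$ is the identity. Let $\rho$ act on each of $W_1,\dots,W_{h-1}$ as the rotation by the angle $\pi/(2(h-1))$. Do this for all towers of height less than $L$, and let $\rho$ be the identity on the orthogonal complement. Put $u_1\coloneqq\rho u$. Then
\[
\|u_1-u\|\le\frac{\pi}{2(L-1)},\qquad u_1^jH_I\subseteq W_j\quad(0\le j<h),\qquad u_1^{h-1}H_I=H_O.
\]
An orbit can enter a short tower only through its entrance, where $\rho$ is trivial. Hence $u_1=u$ on each exit space $H_O$ and on the spaces of the towers of height at least~$L$.

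Since $u_1$ maps $H_K\ominus H_O$ onto $H_K\ominus H_I$, it preserves
\[
H_K^0\coloneqq H_K\ominus\bigoplus_{j=0}^{h-1}u_1^jH_I.
\]
This space is the sum of its intersections with the spaces of the floors, and $u_1$ permutes these intersections cyclically. Take an eigenbasis of $u_1^\ell$ in the intersection with floor $0$, together with its images under $u_1,\dots,u_1^{\ell-1}$. We get a basis of $H_K^0$ in which $u_1$ is monomial, and each of its vectors lies over a single floor.

\smallskip
\emph{Step 2: joining the tall towers.}
To the $i$-th tower attach a triple $(E_i,F_i,h_i)$. It is $(I,O,h)$ if the tower is short. Otherwise it consists of the base, the top floor, and the height. In both cases $h_i\ge L$ and $u_1^{h_i-1}H_{E_i}=H_{F_i}$. The orthogonal complement of the spaces $H^0_K$ is
\[
\bigoplus_i\bigoplus_{j=0}^{h_i-1}u_1^jH_{E_i}.
\]
Choose an orthonormal basis of each $H_{E_i}$ and take its images under $u_1^j$, $0\le j<h_i$. Together with the bases from Step 1, these form a basis $\mathcal B$ of the whole space, and each of its vectors lies in some $H_{[s]}$.

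The map $S$ sends $\bigsqcup F_i$ onto $\bigsqcup E_i$, because it matches their complements. Each $E_i$ and each $SF_i$ lies in one cylinder of length $L$. So for every word $q$ of length $L$,
\begin{equation}\label{e.Vq}
V_q\coloneqq\bigoplus_{E_i\subseteq[q]}H_{E_i}=\bigoplus_{SF_i\subseteq[q]}u_1H_{F_i}.
\end{equation}
Furthermore,
\begin{equation}\label{e.name}
u_1^jV_q\subseteq H_{[q_j]}\qquad(0\le j<L).
\end{equation}
Indeed, if $\varnothing\ne E_i\subseteq[q]$, then $u_1^jH_{E_i}$ lies over the floor that contains $S^jE_i$. That floor meets $[q_j]$, so it is contained in $[q_j]$.

By \eqref{e.Vq}, both $\mathcal B$ and $u_1\mathcal B$ contain a basis of $V_q$. Let $w_q$ be a unitary of $V_q$ taking the latter basis to the former. Write $w_q=\exp(iy_q)$ with $y_q$ self-adjoint and $\|y_q\|\le\pi$, and put $w_q^t\coloneqq\exp(ity_q)$. Let $w$ be $\bigoplus_q w_q$, extended by the identity. Then $wu_1$ is monomial in $\mathcal B$.

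Define a unitary $v$ by
\[
v\coloneqq u_1^j\,w_q^{-1+j/(L-1)}\,u_1^{-j}\quad\text{on }u_1^jV_q\quad(0\le j<L),
\]
and as the identity on the orthogonal complement of these mutually orthogonal spaces. By \eqref{e.name}, $v$ preserves each $H_{[s]}$. The unitary $u'\coloneqq v(wu_1)v^*$ is monomial in the basis $v\mathcal B$. On $u_1^jV_q$ with $j<L-1$ we have $u_1^*u'=u_1^jw_q^{1/(L-1)}u_1^{-j}$. On the orthogonal complement $u'=u_1$; for the spaces $H_{F_i}$ this holds because $v=w^{-1}$ on each $V_q$. Hence $\|u'-u_1\|\le\pi/(L-1)$, and so $\|u'-u\|\le\epsilon$.
\end{proof}

\begin{corollary}\label{c.lamp}
For every finite abelian group $G$, the lamplighter group $G\wr\Z$ is stable.
\end{corollary}

\begin{proof}
A homomorphism from $G\wr\Z$ to the unitary group of $\cQ$ is given by a unitary $u$ and a partition of unity indexed by the characters of $G$, satisfying \eqref{e.commute} for every $R$. Monomial matrices normalize the diagonal ones, so the matrices given by Proposition~\ref{p.monomial} define true representations. Let $\epsilon\to0$ and take a diagonal sequence.
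\end{proof}

\section{Commuting signs}\label{s.signs}

Let $T$ be a homeomorphism of a compact metric space $X$. A \emph{covariant pair} $(\pi,u)$ in a unital $C^*$-algebra consists of a homomorphism $\pi$ from $C(X)$ to that algebra and a unitary $u$ with
\[
u\pi(f)u^*=\pi(f\circ T^{-1})\quad\text{for all }f\in C(X).
\]
In this section we fix a covariant pair in $\cQ$. The zero set of a function $g$ is denoted by $Z(g)$.

\begin{definition}
A \emph{sign} of $g\in C(X,\R)$ is a symmetry $\sigma\in\cQ$ with $\sigma\pi(g)=\pi(|g|)$. An element $e\in\cQ$ is \emph{supported} on a closed set $C$ if $\pi(f)e=e\pi(f)=0$ whenever $f$ vanishes on $C$.
\end{definition}

The multiples of $g$ are dense among the functions vanishing on $Z(g)$. So every sign $\sigma$ of $g$ satisfies
\begin{equation}\label{e.sign}
\sigma\pi(f)=\pi(f)\sigma=\pi(f\sgn g)\quad\text{whenever $f$ vanishes on $Z(g)$.}
\end{equation}
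If $e$ is supported on $C$ and $f=1$ on $C$, then $e=\pi(f)e=e\pi(f)$. These observations and the definitions give three rules.
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item Elements supported on disjoint closed sets have product zero.
\item If $e$ is supported on $C$, and $g$ is positive on all of $C$ or negative on all of $C$, then $e$ commutes with every sign of $g$.
\item If $\sigma$ is a sign of $g$, and $\tau$ is a symmetry with $\tau-\sigma$ supported on $Z(g)$, then $\tau$ is a sign of $g$.
\end{enumerate}

The next lemma makes two signs commute, changing one of them only where the two zero sets cross.

\begin{lemma}\label{l.crossing}
Let $\sigma,\sigma'$ be signs of $g,g'$ that commute with $\pi(C(X))$. Let $C_1,\dots,C_k$ be a partition of $C\coloneqq Z(g)\cap Z(g')$ into closed sets. Then there are elements $e_i$ supported on $C_i$ such that $\sigma+e_1+\dots+e_k$ is a symmetry commuting with $\sigma'$.
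\end{lemma}

\begin{proof}
By \eqref{e.sign}, $[\sigma,\sigma']\pi(f)=0$ if $f$ vanishes on $Z(g)$ or on $Z(g')$. Every function vanishing on $C$ is a sum of two such functions, so $[\sigma,\sigma']$ is supported on $C$. We may therefore assume that $C\ne\varnothing$.

The self-adjoint contraction $x\coloneqq\frac12(\sigma+\sigma'\sigma\sigma')$ commutes with $\sigma'$ and with $\pi(C(X))$, and $x-\sigma$ is supported on $C$. Hence so are $1-x^2$ and $1-|x|=(1+|x|)^{-1}(1-x^2)$. Choose $f_i\in C(X,[0,1])$ equal to $1$ on $C_i$ and to $0$ on $C\setminus C_i$, and let
\[
r_i\coloneqq\pi(f_i)(1-|x|).
\]
Then $r_i$ is positive and supported on $C_i$. The $r_i$ are mutually orthogonal, and their sum is $1-|x|$.

It follows that the joint spectrum of the commuting elements $\sigma',x,r_1,\dots,r_k$ lies in $\{\pm1\}\times\Theta$, where $\Theta$ is the union of the $k$ arcs
\[
t\in[-1,1]\mapsto(t,0,\dots,0,1-|t|,0,\dots,0).
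\]
This is a finite graph. For a finite graph $Y$, every homomorphism $C(Y)\to\cQ$ lifts \cite{Lor,EnS}. So our elements have commuting self-adjoint lifts. Let $x_n$ be the lifts of $x$, and put $\tau\coloneqq[\sgn x_n]$, where $\sgn0\coloneqq1$. This symmetry commutes with $\sigma'$ and with each $r_i$, and $\tau|x|=x$. Therefore
\[
\tau-\sigma=\tau(1-|x|)+(x-\sigma)=\sum_i\big(\tau r_i+\pi(f_i)(x-\sigma)\big),
\]
and the $i$-th term is supported on $C_i$.
\end{proof}

Say that $g_1,\dots,g_m\in C(X,\R)$ are \emph{$R$-generic} if at each point of $X$ at most two of the functions $g_s\circ T^{-j}$, with $1\le s\le m$ and $|j|\le R$, vanish. The following general position statement is of a familiar kind; compare \cite{Kul}.

\begin{lemma}\label{l.generic}
If $\dim X\le2$ and $T$ has finitely many points of period at most $2R$, then $R$-generic tuples are dense in $C(X,\R^m)$.
\end{lemma}

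\begin{proof}
Let $P$ be the set of points of period at most $2R$. After adding small constants, we may assume that no $g_s$ vanishes on $P$. Then there is an open set $U\supseteq P$ on which none of the functions $g_s\circ T^{-j}$ vanishes, and this persists under small perturbations. Cover $X\setminus U$ by finitely many closed sets $V$ such that the sets $T^{-j}V$, $|j|\le R$, are pairwise disjoint.

Fix $V$ and three distinct pairs $(j,s)$. They define a map $V\to\R^3$, and it is an open condition that this map omits $0$. The condition is also dense. Indeed, since $\dim V\le2$, every map $V\to\R^3$ is a uniform limit of maps omitting $0$ \cite[Chapter~VI]{HW}. Any two of the three components involve either different functions $g_s$ or disjoint sets $T^{-j}V$, so by Tietze's theorem they can be perturbed independently. Intersecting finitely many open dense sets proves the lemma.
\end{proof}

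\begin{lemma}\label{l.signs}
Suppose that $\pi$ lifts and that $g_1,\dots,g_m$ are $R$-generic. Then there are signs $\tau_s$ of $g_s$ such that $[\tau_s,u^j\tau_{s'}u^{-j}]=0$ for all $s,s'$ and all $|j|\le R$.
\end{lemma}

\begin{proof}
Let $\pi=[\pi_n]$ and $\sigma_s\coloneqq[\sgn\pi_n(g_s)]$. Order the indices $\alpha=(j,s)\in\Z\times\{1,\dots,m\}$ lexicographically. Call two distinct indices \emph{neighbors} if their first coordinates differ by at most $R$. Put
\[
g_\alpha\coloneqq g_s\circ T^{-j},\qquad Z_\alpha\coloneqq Z(g_\alpha),\qquad\sigma_\alpha\coloneqq u^j\sigma_su^{-j}.
\]
Then $\sigma_\alpha$ is a sign of $g_\alpha$ that commutes with $\pi(C(X))$. If $\beta$ and $\gamma$ are distinct neighbors of $\alpha$, then $Z_\alpha\cap Z_\beta\cap Z_\gamma=\varnothing$.

Let $\alpha<\beta$ be neighbors. Partition $Z_\alpha\cap Z_\beta$ into closed sets according to which of the functions $g_\gamma$ are positive, where $\gamma\neq\beta$ runs over the neighbors of $\alpha$. Lemma~\ref{l.crossing} and (S2) give an element $e_{\alpha\beta}$, supported on $Z_\alpha\cap Z_\beta$, such that:
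\begin{enumerate}
\item $\sigma_\alpha+e_{\alpha\beta}$ is a symmetry commuting with $\sigma_\beta$;
\item $e_{\alpha\beta}$ commutes with every sign of $g_\gamma$, for each neighbor $\gamma\ne\beta$ of $\alpha$.
\end{enumerate}
We make these choices when $\alpha$ has first coordinate $0$, and obtain the others by conjugating with powers of $u$. Define
\[
\tau_\alpha\coloneqq\sigma_\alpha+\sum_{\beta}e_{\alpha\beta},
\]
the sum being over the neighbors $\beta>\alpha$. Its terms have disjoint supports. So (S1) and (a) give
\[
\tau_\alpha^2-1=\sum_\beta\big((\sigma_\alpha+e_{\alpha\beta})^2-1\big)=0.
\]
By (S3), both $\tau_\alpha$ and $\sigma_\alpha+e_{\alpha\beta}$ are signs of $g_\alpha$.

Again let $\alpha<\beta$ be neighbors. By (b), each $e_{\alpha\gamma}$ with $\gamma\ne\beta$ commutes with $\tau_\beta$. Each term $e_{\beta\gamma}$ of $\tau_\beta$ has $\gamma>\beta>\alpha$, so by (b) it commutes with $\sigma_\alpha+e_{\alpha\beta}$. Hence
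\[
[\tau_\alpha,\tau_\beta]=[\sigma_\alpha+e_{\alpha\beta},\tau_\beta]=[\sigma_\alpha+e_{\alpha\beta},\sigma_\beta]=0.
\]
Since $\tau_{(j,s)}=u^j\tau_{(0,s)}u^{-j}$, we can take $\tau_s\coloneqq\tau_{(0,s)}$.
\end{proof}

\section{Lifting covariant pairs}\label{s.lift}

A \emph{$\delta$-pseudo-orbit} is a sequence $x_0,\dots,x_\ell$, with $\ell\ge1$, such that $\dist(Tx_i,x_{i+1})<\delta$ for $i<\ell$. We say that $T$ has \emph{periodic shadowing} if for every $\epsilon>0$ there is $\delta>0$ with this property: for every $\delta$-pseudo-orbit with $x_\ell=x_0$, there is a point $y=T^\ell y$ such that $\dist(T^iy,x_i)<\epsilon$ for all $i$. A covariant pair in $\cQ$ \emph{lifts} if it equals $([\pi_n],[u_n])$ for covariant pairs $(\pi_n,u_n)$ in $M_{k_n}(\C)$.

\begin{theorem}\label{t.lift}
Let $X$ be a compact metric space with $\dim X\le2$. Let $T\colon X\to X$ be a homeomorphism with periodic shadowing and finitely many points of each period. Then a covariant pair $(\pi,u)$ in $\cQ$ lifts if and only if $\pi$ lifts.
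\end{theorem}

\begin{proof}
Suppose that $\pi$ lifts. Fix a finite set $\mathcal F\subseteq C(X,\R)$ and $0<\epsilon<1$. By a diagonal argument, it suffices to find covariant pairs $(\pi'_n,u'_n)$ with
\begin{equation}\label{e.goal}
\|[u'_n]-u\|\le\epsilon\quad\text{and}\quad\|[\pi'_n(f)]-\pi(f)\|\le16\epsilon\quad(f\in\mathcal F).
\end{equation}
Choose $\epsilon_1>0$ such that each $f\in\mathcal F$ varies by at most $\epsilon$ over distances less than $\epsilon_1$. Let $\delta$ correspond to $\epsilon_1$ by periodic shadowing. Choose $\eta>0$ such that $3\eta<\min(\epsilon_1,\delta/2)$, and such that $\dist(x,y)\le3\eta$ implies $\dist(Tx,Ty)<\delta/2$. Let $z_1,\dots,z_m$ be $\eta$-dense in $X$, and let $X_s$ be the closed ball of radius $3\eta$ about $z_s$. Take $R$ from Proposition~\ref{p.monomial} for these $m$ and $\epsilon$.

By Lemma~\ref{l.generic}, there are $R$-generic functions $g_s$ at distance less than $\eta$ from $2\eta-\dist(\cdot,z_s)$. The sets $\{g_s>0\}$ cover $X$, and $\{g_s\ge0\}\subseteq X_s$. Let $\tau_s$ be given by Lemma~\ref{l.signs}, and consider the commuting projections $q_s\coloneqq(1+\tau_s)/2$. By \eqref{e.sign}, $q_s$ is supported on $X_s$ and $1-q_s$ is supported on $\{g_s\le0\}$. So the invertible element $\pi(\sum_s\max(g_s,0))$ annihilates $\prod_s(1-q_s)$, and this product is zero. Therefore the projections
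\[
p_s\coloneqq q_s\prod_{s'<s}(1-q_{s'})
\]
form a partition of unity. It satisfies \eqref{e.commute}, and $p_s$ is supported on $X_s$.

We claim that
\begin{equation}\label{e.band}
\Big\|\pi(f)-\sum_sf(z_s)p_s\Big\|\le15\epsilon\qquad(f\in\mathcal F).
\end{equation}
For $k\in\Z$, let $P_k$ be the sum of the $p_s$ with $k\epsilon\le f(z_s)<(k+1)\epsilon$. It is supported on the set where $(k-1)\epsilon\le f\le(k+2)\epsilon$. Hence $P_l(\pi(f)-k\epsilon)P_k$ has norm at most $2\epsilon$, and it vanishes if $|k-l|\ge4$. So the block matrix of $\pi(f)-\sum_kk\epsilon P_k$ has at most seven nonzero diagonals, each of norm at most $2\epsilon$. This gives \eqref{e.band}.

Apply Proposition~\ref{p.monomial} to get $p_{s,n}$, $u_n'$, and bases. Suppose that $TX_s\cap X_{s'}=\varnothing$. Since $up_su^*$ is supported on $TX_s$, we have $p_{s'}up_s=0$. So $\|p_{s',n}u'_np_{s,n}\|<1$ for large $n$, and then this matrix is zero, because $u'_n$ is monomial.

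Label each basis line in the range of $p_{s,n}$ by the point $z_s$. By the previous paragraph and the choice of $\eta$, the labels along each cycle of $u'_n$ form a periodic $\delta$-pseudo-orbit. Shadowing these cycles, we assign to each basis line $\lambda$ a point $y(\lambda)$, at distance less than $\epsilon_1$ from its label, so that $y(u'_n\lambda)=Ty(\lambda)$. Let $\pi'_n(f)$ act on $\lambda$ as the scalar $f(y(\lambda))$. Then $(\pi'_n,u'_n)$ is a covariant pair, and $\|\pi'_n(f)-\sum_sf(z_s)p_{s,n}\|\le\epsilon$ for $f\in\mathcal F$. Together with \eqref{e.band}, this proves \eqref{e.goal}.
\end{proof}

\begin{remark}
If in addition the \v Cech cohomology $H^2(X;\Q)$ vanishes, then $\pi$ always lifts, by the main theorem of Enders and Shulman \cite{EnS}. In that case every homomorphism $C(X)\rtimes_T\Z\to\cQ$ lifts.
\end{remark}

\section{A parity obstruction}\label{s.parity}

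We first recall three facts. A homomorphism $\psi\colon C(Y)\to\cQ$ induces a map $\psi_*\colon K^0(Y)\to\prod\Z/\bigoplus\Z$, obtained by lifting projections and taking ranks. A pair of commuting unitaries in $M_k(C(Y))$ has a \emph{Bott class} in $K^0(Y)$, namely the image of the rank zero generator of $K^0(\T^2)$ under the homomorphism that the pair defines.
\begin{enumerate}[label={\upshape(W\arabic*)}]
\item The clock and shift matrices $U_n,V_n\in\mathrm U(n)$ define a homomorphism $C(\T^2)\to\cQ$ with winding number $\pm1$ \cite{Voi,EL}.
\item Let $x,y$ be commuting unitaries in $M_k(C(Y))$. Up to a universal sign, the winding numbers of unitary lifts of $\psi(x)$ and $\psi(y)$ represent the image under $\psi_*$ of the Bott class of $(x,y)$ \cite{EL}.
\item A homomorphism $C(\T^2)\to\cQ$ lifts if and only if its winding number vanishes \cite[Corollary~M3]{GL}, \cite[Corollary~6.15]{ELP2}.
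\end{enumerate}
Here the winding numbers of a homomorphism $C(\T^d)\to\cQ$ are those of unitary lifts of the images of the coordinate characters.

The next result shows that the bound on the dimension in Theorem~\ref{t.lift} is sharp.

\begin{proposition}\label{p.three}
Let $T$ be an automorphism of $\T^3$. There is a covariant pair in $\cQ$ that does not lift, although its restriction to $C(\T^3)$ does. Its direct sum with any liftable pair also fails to lift.
\end{proposition}

\begin{proof}
The unitaries $U_n\otimes1$, $V_n\otimes1$, $1\otimes U_n$, and $z_n\coloneqq1\otimes V_n$ define a homomorphism $\psi$ on $C(\T^3\times\T)$. By the Choi--Effros theorem \cite{CE}, its restriction to $C(\T^3)$ has unital completely positive lifts $\psi_n$. Let $F_n\subseteq\T^3$ be the $n$-torsion subgroup, which is $T$-invariant. After composing $\psi_n$ with piecewise multilinear interpolation from $F_n$, we may assume that
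\[
\psi_n(f)=\sum_{x\in F_n}f(x)m_x,\qquad m_x\ge0,\quad\sum_xm_x=1.
\]
On $\ell^2(F_n)\otimes\C^{n^2}$, let $\pi_n(f)$ be multiplication by $f$, and let $u_n$ be the permutation induced by $T$. This is a covariant pair. The isometry $J\xi\coloneqq\sum_x\delta_x\otimes m_x^{1/2}\xi$ satisfies $J^*\pi_n(f)J=\psi_n(f)$, so
\[
\|\pi_n(f)J-J\psi_n(f)\|^2=\|\psi_n(|f|^2)-\psi_n(f)^*\psi_n(f)\|\to0.
\]
Thus $\pi_n(f)$ is asymptotically block diagonal, with $\psi_n(f)$ as the block on the range of $J$. So it asymptotically commutes with the unitary $v_n\coloneqq Jz_nJ^*+1-JJ^*$, and $([\pi_n],[v_nu_n])$ is a covariant pair. We will show that it does not lift.

Let $\beta\colon\T^3\to\mathrm{SU}(2)$ have degree $\pm1$. We apply $\pi_n$ to it entrywise, and write $v_n$ for $v_n\otimes1_2$, and similarly for the other unitaries. The Bott class of $\beta$ and the fourth coordinate is, up to sign, the product of their $K^1$-classes. This is a generator of the top exterior power in $K^0(\T^4)=\bigwedge^{\mathrm{even}}\Z^4$. Up to sign, it is also the product of the Bott classes of the two factors of $\T^2\times\T^2$. So $\psi_*$ sends it to $\pm1$, by (W1). The block on which $v_n=1$ contributes no winding, and (W2) gives
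\begin{equation}\label{e.odd}
\wind(v_n,\pi_n(\beta))=\pm1\quad\text{for large }n.
\end{equation}

For special unitary matrices $y,y'$ that are close to each other, let
\[
D(y',y)\coloneqq\frac1{2\pi i}\tr\log(y'y^{-1})\in\Z.
\]
This integer is locally constant and invariant under simultaneous conjugation. It changes sign when both matrices are inverted. For three matrices within $1/10$ of each other, $D(y'',y)=D(y'',y')+D(y',y)$.

Suppose that our pair lifts to $(\pi'_n,u'_n)$. Let $\kappa\coloneqq\det T=\pm1$. The map $\beta_0\coloneqq\beta\circ T^{-1}$ and the pointwise power $\beta_1\coloneqq\beta^\kappa$ have the same degree. By Hopf's theorem they are joined by a path $\beta_t$ of maps into $\mathrm{SU}(2)$. Fix a large $n$ and put
\[
b\coloneqq\pi_n(\beta),\quad b'\coloneqq\pi'_n(\beta),\quad c_t\coloneqq\pi_n(\beta_t),\quad c'_t\coloneqq\pi'_n(\beta_t).
\]
All these matrices have determinant $1$, since $\pi_n$ and $\pi'_n$ are sums of point evaluations. Also $c'_t$ is close to $c_t$, uniformly in $t$. Hence
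\[
D(c'_0,c_0)=D(c'_1,c_1)=\kappa D(b',b).
\]
On the other hand, $c'_0=u'_nb'u_n'^*$ and $c_0=u_nbu_n^*$. Moving $u'_n$ to $v_nu_n$ along a short path of unitaries, we get
\[
D(c'_0,c_0)=D(b',b)+D(u'_nbu_n'^*,c_0)=D(b',b)+\wind(v_n,c_0).
\]
So $\wind(v_n,c_0)=(\kappa-1)D(b',b)$ is even. This contradicts \eqref{e.odd}, applied to $\beta_0$.

Adding a liftable pair only enlarges $(\pi_n,u_n)$ and replaces $v_n$ by $v_n\oplus1$. So the same argument proves the last assertion.
\end{proof}

\section{Surfaces with nowhere dense orbits}\label{s.thin}

In this section $T$ is a hyperbolic automorphism of $X=\R^d/\Z^d$. We also write $T$ for its linear lift, and $\R^d=E^\s\oplus E^\uu$ for the splitting into stable and unstable spaces. Subsets of $\R^d$ are projected to $X$ without change of notation. Let $S^b$ be the unit sphere of the maximum norm on $\R^{b+1}$.

The first lemma is a version of the constructions of invariant sets by Hancock \cite{Han} and Przytycki \cite{Prz}.

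\begin{lemma}\label{l.sphere}
Let $0\le b<\dim E^\uu$. There are a continuous map $\gamma^\uu\colon S^b\to E^\uu$ and a linear map $L^\uu\colon E^\uu\to\R^{b+1}$ such that:
\begin{enumerate}
\item $L^\uu\circ\gamma^\uu$ omits $0$ and is homotopic in $\R^{b+1}\setminus\{0\}$ to the inclusion;
\item $\bigcup_{j\in\Z}T^j\gamma^\uu(S^b)$ is nowhere dense in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Select $\dim E^\uu$ of the standard coordinates of $\R^d$ that restrict to a coordinate system on $E^\uu$, and give $E^\uu$ the corresponding maximum norm. Let $G\subseteq E^\uu$ be the set where some selected coordinate is an integer. Every continuous map $S^b\to E^\uu$ is within distance $2$ of a continuous map into $G$. Indeed, as $b<\dim E^\uu$, we can perturb it to avoid the centers of the unit cubes, and then project radially in each cube.

Choose $N$ with $\|T^{-N}|_{E^\uu}\|\le1/10$. Let $\gamma_0$ be the inclusion of $S^b$ in the first $b+1$ selected coordinates, and let $L^\uu$ be the projection to those coordinates. For $j\ge1$, choose $\gamma_j$ such that $T^{Nj}\gamma_j$ takes values in $G$ and is within $2$ of $T^{Nj}\gamma_{j-1}$. The maps $\gamma_j$ converge uniformly to a map $\gamma^\uu$, and
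\[
\|T^{Nj}(\gamma^\uu-\gamma_j)\|\le2/9\quad\text{for all }j\ge0.
\]
The case $j=0$ gives (a).

Let $Y$ be the closure in $X$ of $\bigcup_{j\ge1}T^{Nj}\gamma^\uu(S^b)$. It misses the open set where all selected coordinates lie in $(1/4,3/4)$ modulo $1$. Since $T^NY\subseteq Y$ and $T^N$ is topologically mixing, $Y$ has empty interior. The set in (b) is covered by $Y,TY,\dots,T^{N-1}Y$ and a bounded subset of $E^\uu$, so it is nowhere dense.
\end{proof}

\begin{lemma}\label{l.chain}
Let $\Lambda_0\ni0$ be a closed, invariant, nowhere dense subset of $X$. Then $\Lambda_0$ is contained in a closed, invariant, nowhere dense set $\Lambda$ such that, for all $y,y'\in\Lambda_0$ and $\delta>0$, there is a $\delta$-pseudo-orbit in $\Lambda$ from $y$ to $y'$.
\end{lemma}

\begin{proof}
Choose closed balls $D^\s\subseteq E^\s$ and $D^\uu\subseteq E^\uu$, centered at $0$, such that $D^\s+D^\uu$ covers $X$. Define subsets of $X$ by
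\[
\Lambda_1\coloneqq D^\s\cap(\Lambda_0+D^\uu),\quad\Lambda_2\coloneqq D^\uu\cap(\Lambda_0+D^\s),\quad\Lambda\coloneqq\Lambda_0\cup\bigcup_{j\in\Z}T^j(\Lambda_1\cup\Lambda_2).
\]
The sets $\Lambda_1$ and $\Lambda_2$ are compact and nowhere dense, and their iterates approach $\Lambda_0$ uniformly as $|j|\to\infty$. So $\Lambda$ is closed, and it is nowhere dense by Baire's theorem.

Given $y\in\Lambda_0$ and a large $k$, there is a point $z\in D^\s\cap(T^ky+D^\uu)\subseteq\Lambda_1$. Then $y,T^{-k+1}z,\dots,T^{k-1}z,0$ is a $\delta$-pseudo-orbit. In the same way, a point of $D^\uu\cap(T^{-k}y'+D^\s)\subseteq\Lambda_2$ provides a $\delta$-pseudo-orbit from $0$ to $y'$.
\end{proof}

\begin{proposition}\label{p.four}
If $d\ge4$, there is a covariant pair $(\pi,u)$ in $\cQ$ such that the winding numbers of $\pi$ vanish but $\pi$ does not lift.
\end{proposition}

\begin{proof}
\emph{Step 1: an isolated surface.}
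Since $d\ge4$, we can choose integers $0\le a<\dim E^\s$ and $0\le b<\dim E^\uu$ with $a+b=2$. Then $M\coloneqq S^a\times S^b$ is a torus or a pair of spheres. Lemma~\ref{l.sphere} gives $\gamma^\uu$ and $L^\uu$. Applied to $T^{-1}$, it gives $\gamma^\s\colon S^a\to E^\s$ and $L^\s$. Let $\Lambda_0$ be the closure of the union of the orbits of the two images, and take $\Lambda$ from Lemma~\ref{l.chain}.

Points homoclinic to $0$ are dense, so there is $q\notin\Lambda$ with $T^jq\to0$ as $|j|\to\infty$. Choose $0<r<1/4$ such that $q$ is at distance more than $3r$ from $\Lambda$ and from every $T^jq$ with $j\ne0$. Choose $j_0$ such that $\dist(T^jq,0)<r$ for $|j|>j_0$. Replace $\gamma^\s$ by a forward iterate and $\gamma^\uu$ by a backward iterate, and adjust $L^\s$ and $L^\uu$ accordingly. This does not change $\Lambda$, and it allows us to assume that, in the Euclidean norm,
\[
\|T^j\gamma^\s\|<r/4\quad(j\ge-j_0),\qquad\|T^j\gamma^\uu\|<r/4\quad(j\le j_0).
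\]
Define $\theta\colon M\to X$ by $\theta(x,y)\coloneqq q+\gamma^\s(x)+\gamma^\uu(y)$. Its image lies in the open ball $B(q,r/2)$. For $0<|j|\le j_0$, the set $T^j\theta(M)$ is within $r/2$ of $T^jq$. For $|j|>j_0$, it is within $5r/4$ of $\Lambda_0$. Hence
\begin{equation}\label{e.isolated}
B(q,r)\text{ is disjoint from $\Lambda$ and from all the sets $T^j\theta(M)$, $j\ne0$.}
\end{equation}
Regarding $\gamma^\s$ and $\gamma^\uu$ as maps on $M$, we also have, uniformly as $n\to\infty$,
\begin{equation}\label{e.collapse}
\dist(T^n\theta,T^n\gamma^\uu)\to0,\qquad\dist(T^{-n}\theta,T^{-n}\gamma^\s)\to0.
\end{equation}

\emph{Step 2: a model on $M$.}
There is a homomorphism $\psi\colon C(M)\to\cQ$ whose restrictions to $C(S^a)$ and $C(S^b)$ lift, and a class $\xi\in K^0(M)$, of rank zero at every point, with $\psi_*(\xi)=(1,1,\dots)$. If $M$ is a torus, use (W1) and (W2).

If $M$ is a pair of spheres, fix a map $\T^2\to S^2$ of degree one. Use it to push the homomorphism defined by $(U_k,V_k)$ to one sphere, and the one defined by $(V_k,U_k)$ to the other. Let $\psi$ be the direct sum. Let $\xi$ be a suitable rank zero generator on the first sphere, and zero on the second. The two winding numbers cancel, so the restriction of $\psi$ to $C(S^2)$ lifts by (W3). The restriction to $C(S^0)$ clearly lifts.

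\smallskip
\emph{Step 3: the covariant pair.}
Let $\psi_k$ be unital completely positive lifts of $\psi$. Let $\psi^\s_k$ and $\psi^\uu_k$ be homomorphisms lifting its restrictions to $C(S^a)$ and $C(S^b)$. Fix a dense sequence in $C(X)$. For each $n$, choose $k=k(n)\ge n$ so large that the following hold up to errors of at most $1/n$, for the first $n$ functions $f$ of the sequence:
\begin{itemize}
\item $\psi_k$ is multiplicative on the functions $f\circ T^j\theta$, $|j|\le n$;
\item $\psi_k$ agrees with $\psi_k^\uu$ on $f\circ T^n\gamma^\uu$, and with $\psi_k^\s$ on $f\circ T^{-n}\gamma^\s$.
\end{itemize}
Each $T^j\theta$ is null-homotopic. So by (W2) we can also require, for $|j|\le n$, that the unitary parts of the images of the coordinate characters under $f\mapsto\psi_k(f\circ T^j\theta)$ have zero winding numbers.

Let $\nu$ be the size of the matrices $\psi_k(\cdot)$. The representation $f\mapsto\psi^\uu_k(f\circ T^n\gamma^\uu)$ is a sum of evaluations at points $y_1,\dots,y_\nu\in\Lambda_0$. Likewise, $f\mapsto\psi^\s_k(f\circ T^{-n}\gamma^\s)$ is a sum of evaluations at points $y'_1,\dots,y'_\nu\in\Lambda_0$. Join $y_i$ to $y'_i$ by a $1/n$-pseudo-orbit $z_{i,0},\dots,z_{i,l_i}$ in $\Lambda$, and set
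\[
\Phi_n(f)\coloneqq\bigoplus_{j=-n}^{n-1}\psi_k(f\circ T^j\theta)\ \oplus\ \bigoplus_{i=1}^\nu\bigoplus_{l=0}^{l_i-1}f(z_{i,l}).
\]
Then $\pi\coloneqq[\Phi_n]$ is a homomorphism whose winding numbers vanish.

Each of $\Phi_n(f)$ and $\Phi_n(f\circ T)$ can be conjugated, by a unitary independent of $f$, to a matrix whose distance from
\[
\bigoplus_{|j|<n}\psi_k(f\circ T^j\theta)\ \oplus\ \bigoplus_{i=1}^\nu\bigoplus_{l=0}^{l_i}f(z_{i,l})
\]
tends to $0$. Indeed, by \eqref{e.collapse}, the block $\psi_k(f\circ T^{-n}\theta)$ of $\Phi_n(f)$ supplies the entries with $l=l_i$. In $\Phi_n(f\circ T)$, the block $\psi_k(f\circ T^n\theta)$ supplies the entries with $l=0$, and the values $f(Tz_{i,l})$ supply the rest. So there is a unitary $u$ with $u\pi(f\circ T)u^*=\pi(f)$ for all $f$. That is, $(\pi,u)$ is covariant.

\smallskip
\emph{Step 4: $\pi$ does not lift.}
Write the points of $B(q,r/2)$ as $q+v^\s+v^\uu$. On a compact neighborhood $C\subseteq B(q,r/2)$ of $\theta(M)$, the vectors $L^\s v^\s$ and $L^\uu v^\uu$ are nonzero. Normalizing them gives a map $h\colon C\to M$, and $h\circ\theta$ is homotopic to the identity. Let
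\[
Y\coloneqq C\sqcup\big(X\setminus B(q,3r/4)\big),
\]
and let $\xi'\in K^0(Y)$ equal $h^*\xi$ on $C$ and zero elsewhere. By \eqref{e.isolated}, $\pi$ factors through restriction to a compact subset of the interior of $Y$, and only the block $j=0$ of $\Phi_n$ meets $C$. Therefore $\pi_*(\xi')=(1,1,\dots)$.

If $\pi$ lifted to homomorphisms $\pi_n$, then for large $n$ each $\pi_n$ would be a sum of evaluations at points of $Y$. Since $\xi'$ has rank zero at every point, this would give $\pi_*(\xi')=0$, a contradiction.
\end{proof}

\section{Torus bundles}\label{s.bundles}

Let $T$ be the automorphism of $\T^d$ given by the inverse transpose of $A$, and identify $\Z^d$ with the group of characters of $\T^d$. Then homomorphisms from $\Gamma_A$ to the unitary group of a unital $C^*$-algebra are the same as covariant pairs for $T$. So an asymptotic representation of $\Gamma_A$ defines a covariant pair in $\cQ$, and every such pair arises in this way. The asymptotic representation is correctable exactly when the pair lifts.

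\begin{proof}[Proof of Theorem~\ref{t.conditional}]
A hyperbolic toral automorphism has finitely many points of each period. It has periodic shadowing by the Anosov closing lemma \cite[Theorem~6.4.15]{KH}. So (a) follows from Theorem~\ref{t.lift} and (W3). Part (b) follows from Proposition~\ref{p.three} if $d=3$, and from Proposition~\ref{p.four} if $d\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
If $d=1$ and $A=-1$, then $\Gamma_A$ is the Klein bottle group, which is stable \cite{ELP1}, \cite[Theorem~4.9]{ESS}.

Suppose that $d=2$, $\det A=-1$, and $\tr A\ne0$. Then $A$ is hyperbolic. For a covariant pair $(\pi,u)$ in $\cQ$, the map $\pi_*$ is $T$-invariant, while $T$ reverses the sign of the Bott class of $\T^2$. Since $\prod\Z/\bigoplus\Z$ is torsion free, (W2) shows that the winding number vanishes. So $\Gamma_A$ is stable, by Theorem~\ref{t.conditional}(a).

Conversely, suppose that $\Gamma_A$ is stable. By Dadarlat's theorem \cite{Dad}, a stable, countable, amenable linear group $\Gamma$ has $H^{2k}(\Gamma;\Q)=0$ for all $k\ge1$. If $1$ were an eigenvalue of $\bigwedge^jA$ for some $1\le j\le d$, then the Wang sequence would make both $H^j(\Gamma_A;\Q)$ and $H^{j+1}(\Gamma_A;\Q)$ nonzero. Hence no nonempty subfamily of the eigenvalues of $A$, counted with multiplicity, has product $1$.

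The roots of each monic irreducible factor of the characteristic polynomial have product $\pm1$, hence $-1$. So there is only one such factor, and $\det A=-1$. If $d=1$, this means $A=-1$. If $d\ge2$, irreducibility excludes the eigenvalues $\pm1$. A non-real eigenvalue of modulus $1$ is also excluded, since its product with its conjugate is $1$. So $A$ is hyperbolic, and Theorem~\ref{t.conditional}(b) forces $d=2$. Finally $\tr A\ne0$, as the eigenvalues would otherwise be $\pm1$.
\end{proof}

\section{Further comments}\label{s.comments}

Periodic pseudo-orbits were used to build almost representations of crossed products by Pimsner \cite{Pim}. The proof of Theorem~\ref{t.lift} gives a converse in low dimension: when $\dim X\le2$ and there are finitely many points of each period, every covariant pair with liftable $\pi$ is close to one built from pseudo-orbits.

For the normalized Hilbert--Schmidt norm, Levit and Vigdorovich \cite{LV} relate the stability of metabelian groups to the density of periodic measures. Dogon and Vidick \cite{DV} use towers over the full shift to obtain polynomial bounds for the lamplighter group. That norm ignores subspaces of small relative dimension, so these results do not give Corollary~\ref{c.lamp}.

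We have not estimated the rate of stability in Theorem~\ref{t.main}. Our results also leave out the closed Sol manifolds that do not fiber over the circle. Treating them in the same way would require capturing towers for actions of the infinite dihedral group. Finally, we do not know whether Theorem~\ref{t.conditional}(a) has an analogue for the Heisenberg group, where periodic points fill circles and shadowing fails.

\end{document}
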